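\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\kk}{\Bbbk}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ot}{\otimes}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ger}{\mathcal Ger}
\newcommand{\Br}{\mathcal Br}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mc}[2]{\langle #1\,|\,#2\rangle}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\title{Open-closed pairs and quantization of Lie bialgebroids}
\author{Claude}
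\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lie bialgebroid is the classical limit of a quantum groupoid, as conjectured by Ping Xu. The quantization is functorial. For each formal Poisson structure on the base it is an equivalence between (i) formal Lie bialgebroids which induce that Poisson structure and (ii) local quantum groupoids over the corresponding star product.

The quantum groupoid is obtained as the two-sided bar construction of an open-closed pair, that is, of an associative algebra together with a brace algebra mapping to its Hochschild complex.
\end{abstract}
\maketitle

\section{\bf Introduction}

{\bf 1.1. The quantization problem.}
Merkulov's Poisson--Schouten algebras $\mathfrak g_d$ \cite[\S 7.2.2]{Me} put several quantization problems into one family. For $d=2$ their Maurer--Cartan elements are Poisson structures, which were quantized by Kontsevich \cite{Ko}. For $d=3$ and generators of degree one they include Lie bialgebras, which were quantized by Etingof and Kazhdan \cite{EK}. When generators of degree zero are also present, as in the algebra $\mathfrak g_3(V^*[1]\oplus V)$ of \cite[\S 9.5]{Me}, they include {\em Lie bialgebroids} \cite{Ro}. These are the infinitesimal objects of Poisson groupoids \cite{MX}, and both Poisson manifolds and Lie bialgebras are special cases.

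Xu \cite{Xu} defined a {\em quantum groupoid} as a deformation of the enveloping bialgebroid of a Lie algebroid. He showed that its classical limit is a Lie bialgebroid and conjectured that every Lie bialgebroid arises in this way. He settled the regular triangular case, and Calaque \cite{Ca} the general triangular case. Chemla and Gavarini \cite{CG} showed that quantizability is preserved by duality. Morand \cite{Mo} found a graph cohomology class which obstructs a natural graph-theoretic approach to the general case. To our knowledge the conjecture has remained open.

\medskip

{\bf 1.2. Main results.}
Let $\kk$ be a field of characteristic zero. Throughout the paper $R$ is one of the following algebras:
\begin{itemize}
\item[(a)] the coordinate ring of a smooth affine variety over $\kk$;
\item[(b)] the algebra $C^\infty(M,\kk)$ of a smooth manifold, with $\kk=\mathbb R$ or $\mathbb C$;
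\item[(c)] the algebra $\kk[[x_1,\ldots,x_n]]$.
\end{itemize}
We fix a formality morphism for $R$ as in \S 2.4. It assigns to each formal Poisson structure $\pi$ a star product algebra $A_\pi$. In cases (b) and (c) a quantum groupoid is called {\em local} if the product of its base is bidifferential and it acts on the base by differential operators. In case (a) every quantum groupoid is called local.

\begin{thmA}
Every Lie bialgebroid over $R$ is the classical limit of a local quantum groupoid. This quantum groupoid can be chosen functorially with respect to morphisms of Lie bialgebroids over $R$.
\end{thmA}

The functor, which we denote by $\sQ$, is defined on all formal Lie bialgebroids, that is, on Lie bialgebroids over $R[[\hbar]]$ whose cobracket vanishes modulo $\hbar$.

\begin{thmB}
For every formal Poisson structure $\pi$, the functor $\sQ$ is an equivalence from the groupoid of formal Lie bialgebroids which induce $\pi$ to the groupoid of local quantum groupoids with base $A_\pi$. Here all isomorphisms are the identity on the base. Moreover, the base of every local quantum groupoid is isomorphic to some $A_\pi$.
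\end{thmB}

For $R=\kk$ this is the correspondence of Etingof and Kazhdan. For the tangent Lie algebroid, Theorem A gives star products. We do not obtain independent proofs of these two results, since our starting point is Tamarkin's formality theorem.

\medskip

{\bf 1.3. Open-closed pairs.}
An open-closed homotopy algebra can be viewed as an $L_\infty$-morphism from a ``closed'' Lie algebra to the Hochschild complex of an ``open'' algebra $A$ \cite[\S 4.2.1]{Me}. We use a richer structure, a morphism of {\em brace} algebras $C\to \CH(A)$. The anchor of a Lie bialgebroid is a morphism from a dg Gerstenhaber algebra to the Poisson complex of the base, and formality turns it into such a pair. Our main observation is that
$$
\mathrm{Tor}^C(A,A)
$$
is then concentrated in degree zero and is a strict bialgebroid over $A$. No higher homotopies survive, so there are no obstructions to remove.

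Several ideas come from earlier work. Over a point, Tamarkin \cite{Ta2} quantized Lie bialgebras by combining the formality of the little disks operad with Koszul duality. Safronov \cite{Sa} interpreted Poisson groupoids as $1$-shifted coisotropic structures, and the homotopical quantization of shifted coisotropic structures is discussed in \cite{MS,Pr}. Our calculus of matrix coefficients is modelled on Tannaka duality for bialgebroids \cite{Ph}. The proof of Theorem B uses Deligne's d\'ecalage \cite{De}.

\medskip

{\bf 1.4. Content of the paper.}
Section 2 recalls the definitions and the formality theorem. In \S 3 we construct the bialgebroid of an open-closed pair. In \S 4 we compute its classical limit and prove Theorem A. In \S 5 we reverse the construction and prove Theorem B.

\medskip

{\bf 1.5. Some notation.}
Differentials have degree $+1$. The letter $K$ denotes a local Artin $\kk$-algebra with maximal ideal $\fm$ and residue field $\kk$. Algebras and comodules over $K$ are assumed to be free as graded $K$-modules, $\ot$ means $\ot_K$, and $X_0:=X/\fm X$. A chain map is an {\em equivalence} if it is a quasi-isomorphism modulo $\fm$; it is then a quasi-isomorphism. We use the same words over $\kk[[\hbar]]$, with $\fm=(\hbar)$ and ``torsion-free'' in place of ``free''. We write $\kk[\epsilon]$ for the dual numbers.

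We put $\cT_{poly}:=\wedge_R\mathrm{Der}(R)$. The symbol $\CH(R)$ denotes the full Hochschild cochain complex in case (a), and its polydifferential subcomplex in cases (b) and (c). The same convention applies to star products on $R$. Algebras over the Gerstenhaber and brace operads need not have units.

\section{\bf Lie bialgebroids, quantum groupoids and formality}

\subsection{Lie bialgebroids}
A {\em Lie algebroid} over $R\ot_\kk K$ is a finitely generated projective module $L$ with a $K$-linear Gerstenhaber bracket on its exterior algebra $\wedge L$, where $L$ has degree $1$. Its anchor is $\rho(x)(r):=[x,r]$. A {\em Lie bialgebroid} is a Lie algebroid with a $K$-linear differential $\delta$ on $\wedge L$ which is a derivation of the product and of the bracket \cite{MX,KS}. Morphisms are module maps which induce morphisms of dg Gerstenhaber algebras.

A {\em $K$-Lie bialgebroid} is one with $\delta\equiv0$ modulo $\fm$. A {\em formal} Lie bialgebroid is the limit of a compatible system of these over the rings $\kk[\hbar]/\hbar^n$. An ordinary Lie bialgebroid $(L,\delta)$ over $R$ gives the formal one $(L[[\hbar]],\hbar\delta)$.

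The following lemma is well known \cite{MX,KS}. The minus sign is chosen to match Xu's convention for classical limits.

\begin{lemma}\label{anchor}
There is a unique bivector $\pi$ with $[\pi,r]=-\rho(\delta r)$ for all functions $r$. It is Poisson, and
$$
\wedge\rho:\ (\wedge L,-\delta)\longrightarrow \cT_\pi:=(\cT_{poly}\ot_\kk K,[\pi,\ ])
$$
is a morphism of dg Gerstenhaber algebras.
\end{lemma}

\begin{proof}
Applying $\delta$ to $[r,r']=0$ shows that the biderivation $\rho(\delta r)(r')$ is skew. This defines $\pi$. Applying $\delta$ to $[x,r]$ for $x\in L$ shows that $-\wedge^2\!\rho\,(\delta x)$ and $[\pi,\rho x]$ have the same bracket with every function, so they are equal. Hence $\wedge\rho$ commutes with the differentials. Finally, $\delta^2r=0$ gives $[[\pi,\pi],r]=0$ for all $r$.
\end{proof}

We say that $L$ {\em induces} $\pi$.

\subsection{Quantum groupoids}
A {\em bialgebroid} over a unital algebra $A$ is a unital algebra $H$ with homomorphisms $s:A\to H$ and $t:A^{op}\to H$ whose images commute, and with a coassociative coproduct $\Delta:H\to H\ot_AH$ with counit $\varepsilon:H\to A$. Both $\Delta$ and $\varepsilon$ are maps of bimodules for the structure $a\cdot h\cdot a'=s(a)t(a')h$. One requires $\Delta(1)=1\ot1$, $\varepsilon(1)=1$, and
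\begin{gather}
\textstyle\sum h_{(1)}t(a)\ot h_{(2)}=\sum h_{(1)}\ot h_{(2)}s(a),\label{ax1}\\
\Delta(hh')=\Delta(h)\Delta(h'),\label{ax2}\\
\varepsilon(hh')=\varepsilon\big(h\,s(\varepsilon h')\big)=\varepsilon\big(h\,t(\varepsilon h')\big).\label{ax3}
\end{gather}
Then $H$ acts on $A$ by $h\triangleright a:=\varepsilon(h\,s(a))$. This notion is equivalent to Xu's Hopf algebroid with an anchor \cite{BM}. The enveloping algebra $U(L)$ of a Lie algebroid is a bialgebroid with $s=t$, and its module of primitive elements is $L$.

A {\em $K$-quantum groupoid} is a bialgebroid $(H,A)$ over $K$ whose reduction modulo $\fm$ is $(U(L_0),R)$ for some Lie algebroid $L_0$. A {\em quantum groupoid} is the limit of a compatible system of these over the rings $\kk[\hbar]/\hbar^n$. Its {\em classical limit} \cite{Xu} is $L_0$ with the differential defined by
\begin{equation}\label{limit}
s(\tilde r)-t(\tilde r)\equiv\hbar\,\delta r,\qquad
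\Delta\tilde x-\tilde x\ot1-1\ot\tilde x\equiv\hbar\,\Delta^1x \pmod{\hbar^2},\qquad
\delta x:=\Delta^1x-(\Delta^1x)^{op}.
\end{equation}
Here $\tilde r,\tilde x$ are arbitrary lifts of $r\in R$ and $x\in L_0$, and $y\wedge z$ is identified with $y\ot z-z\ot y$. The same formulae make sense over $\kk[\epsilon]$.

\subsection{Brace algebras}
Let $\Br$ be the brace operad of Kontsevich and Soibelman \cite{KoSo}. A brace algebra is an $A_\infty$-algebra $C$ with operations $c\{c_1,\ldots,c_n\}$ which make the bar construction
$$
\sB C:=\bigoplus_{n\geq0}(C[1])^{\ot n}
$$
into a dg bialgebra \cite{GJ,GV}. The coproduct is deconcatenation and the unit is the empty word. The product of two non-empty words has a component of length one only in the case $[c]\cdot[c_1|\ldots|c_n]$, where this component is $[c\{c_1,\ldots,c_n\}]$. Modulo shorter words the product is the shuffle product.

We write $\cup$ for the binary product of $C$. Our signs are such that $d[c]=-[dc]$ and the length one component of $d[c|c']$ is $(-1)^{|c|}[c\cup c']$. The product $\cup$ and the commutator of $c\{c'\}$ make $H^\bullet(C)$ into a Gerstenhaber algebra.

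Every non-symmetric operad with an associative multiplication gives a brace algebra \cite{GV}. For the endomorphism operad of an algebra this is its Hochschild complex.

\subsection{The formality theorem}
Let $\Ger_\infty$ be the Koszul resolution of the Gerstenhaber operad $\Ger$. We use the following known result.

\begin{theorem}\label{formality}
There is a quasi-isomorphism of operads $\iota:\Ger_\infty\to\Br$, inducing the above Gerstenhaber structure on cohomology, with the following properties.
\begin{itemize}
\item[(i)] There is an $\infty$-quasi-isomorphism of $\Ger_\infty$-algebras $\mathcal U:\cT_{poly}\rightsquigarrow\iota^*\CH(R)$ which induces the Hochschild--Kostant--Rosenberg isomorphism.
\item[(ii)] The functor $\iota^*$ commutes with twisting by Maurer--Cartan elements.
\end{itemize}
\end{theorem}

Part (i) is Tamarkin's theorem \cite{Ta1}; for its global forms see \cite{DTT,Ha,CV}. It depends only on the homotopy class of $\iota$, and that class contains a representative satisfying (ii) by \cite{DW}.

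Let $\pi\in\cT^2_{poly}\ot_\kk\fm$ be Poisson. The $L_\infty$-part of $\mathcal U$ sends it to an associative deformation $A_\pi$ of $R$. Like every deformation of a unital algebra, $A_\pi$ has a unit. Twisting $\mathcal U$ by $\pi$ and using (ii), we get an $\infty$-morphism
\begin{equation}\label{twisted}
\mathcal U^\pi:\cT_\pi\rightsquigarrow\iota^*\CH(A_\pi).
\end{equation}
It reduces to $\mathcal U$ modulo $\fm$ and commutes with change of $K$.

For a dg Gerstenhaber algebra $\cG$ let $\sC(\cG)$ be the brace algebra obtained by applying the Gerstenhaber bar construction and then the cobar construction relative to $\iota$ \cite[Ch.~11]{LV}. We need two standard properties of this functor. First, brace morphisms $\sC(\cG)\to C$ are the same as $\infty$-morphisms $\cG\rightsquigarrow\iota^*C$. Second, as $\iota$ is a quasi-isomorphism, the linear part
\begin{equation}\label{unit}
i:\cG\longrightarrow\sC(\cG)
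\end{equation}
of the universal $\infty$-morphism is an equivalence, and induces an isomorphism of Gerstenhaber algebras on cohomology. Thus (\ref{twisted}) gives a functor
\begin{equation}\label{functorC}
(\cG\to\cT_\pi)\ \longmapsto\ \big(\sC(\cG)\to\CH(A_\pi)\big).
\end{equation}
It preserves equivalences and commutes with change of $K$. The same construction works over $\kk[[\hbar]]$.

\section{\bf The bialgebroid of an open-closed pair}

\subsection{An action on twisted complexes}
An {\em open-closed pair} consists of a unital algebra $A$ in degree zero, a brace algebra $C$, and a brace morphism $f$ from $C$ to the Hochschild complex of $A$. Let $p:C\to A$ be $f$ followed by the projection to $0$-cochains. Let $\tau:\sB C\to A$ be the twisting cochain which sends $[c]$ to $p(c)$ and all other words to zero.

The bar construction $\sB A$ is a quotient of the bar construction of the Hochschild complex, by projection of each letter to its $0$-cochain. The kernel is a dg left ideal, because the $0$-cochain of $c\{c_1,\ldots,c_n\}$ depends only on $c$ and the $0$-cochains of the $c_j$. Hence we get an associative action
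\begin{equation}\label{action}
\sB C\ot\sB A\longrightarrow\sB A
\end{equation}
which is a morphism of dg coalgebras. Denote by $\alpha_n(w;a_1,\ldots,a_n)\in A$ the length one component of $w\cdot[a_1|\ldots|a_n]$. The only non-zero values are
$$
\alpha_1(1;a)=a,\qquad \alpha_n([c];a_1,\ldots,a_n)=\pm f(c)(a_1,\ldots,a_n)\quad\text{for } |c|=n\geq0,
$$
with the sign $+$ for $n\leq1$.

All comodules below are right dg comodules. For a $\sB A$-comodule $W$, the length one component of the coaction is a map $m_W:W\to W\ot A$ of degree one. It defines a complex of free right $A$-modules
$$
E(W):=(W\ot A,\ d+m_W).
$$
Let $\Tw$ be the category whose objects are the $\sB A$-comodules and whose morphisms are homotopy classes of $A$-linear chain maps $E(W)\to E(W')$. The trivial comodule $K$ gives an object $\one$ with endomorphism algebra $A$. If $V$ is a $\sB C$-comodule, then (\ref{action}) makes $V\ot W$ into a $\sB A$-comodule.

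\begin{lemma}\label{Phi}
The assignment $W\mapsto V\ot W$ extends to a $K$-linear functor $\Phi_V:\Tw\to\Tw$ such that
\begin{itemize}
\item[(i)] $\Phi_K=\mathrm{Id}$ and $\Phi_V\Phi_{V'}=\Phi_{V\ot V'}$;
\item[(ii)] each comodule map $u:V\to V'$ gives a natural transformation $u\ot1:\Phi_V\to\Phi_{V'}$;
\item[(iii)] $\Phi_V(g)=1\ot g$ if $g$ is induced by a map of $\sB A$-comodules.
\end{itemize}
In particular, $\Phi_V$ preserves direct sums.
\end{lemma}

\begin{proof}
Let $g_j:W_j\to W_{j-1}\ot A$, $1\leq j\leq n$, be linear maps. Compose them without multiplying the factors from $A$, and write the result as $w\mapsto\sum w'\ot a_1\ot\ldots\ot a_n$. With Koszul signs, set
$$
\alpha^V(g_1,\ldots,g_n)(v\ot w):=\sum\pm\, v_{(0)}\ot w'\ot\alpha_n(v_{(1)};a_1,\ldots,a_n).
$$
Then $m_{V\ot W}=\sum_{n\geq 0}\alpha^V(m_W,\ldots,m_W)$. For $g:E(W)\to E(W')$ define
\begin{equation}\label{Phig}
\Phi_V(g):=\sum\alpha^V(m_{W'},\ldots,m_{W'},g,m_W,\ldots,m_W).
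\end{equation}
These sums are finite on each $v\ot w$, since only finitely many arities occur in the coaction on $v$.

The fact that (\ref{action}) is a map of dg coalgebras says that $(\alpha_n)_{n\geq0}$ is an $A_\infty$-morphism, with constant term $\tau$, from $A$ to the convolution algebra $\mathrm{Hom}(\sB C,A)$. This algebra acts on $V\ot A$ through the coaction, and (\ref{Phig}) is the usual extension of an $A_\infty$-morphism to twisted complexes. Its first two equations say that $g\mapsto\Phi_V(g)$ is a chain map and that, for closed $g$ and $g'$, the maps $\Phi_V(g'g)$ and $\Phi_V(g')\Phi_V(g)$ are homotopic. The homotopy is $\sum\pm\alpha^V(\ldots,g',\ldots,g,\ldots)$, with the maps $m$ in the remaining places.

The chain map $\Phi_V(\id)$ is the identity plus a term which applies the length one part of the coaction to $V$. This term is locally nilpotent, so $\Phi_V(\id)$ is invertible. It is also idempotent in $\Tw$, hence equal to the identity there. So $\Phi_V$ is a functor.

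The cone of a closed map $g$ is again a $\sB A$-comodule, and $V\ot\mathrm{Cone}(g)=\mathrm{Cone}(\Phi_Vg)$ by (\ref{Phig}). Thus (i) follows from the associativity of (\ref{action}). Property (ii) is immediate from (\ref{Phig}). In (iii) the map $g$ commutes with the maps $m$, so $\Phi_V(g)=(1\ot g)\Phi_V(\id)$.
\end{proof}

\subsection{Matrix coefficients}
For a $\sB C$-comodule $V$ put $E_V:=E(\Phi_V\one)=V\ot_\tau A$. A {\em vector} of $V$ is a morphism $x:\one\to\Phi_V\one$ in $\Tw$, that is, an element of $H^0(E_V)$. A {\em covector} is a morphism $\varphi:\Phi_V\one\to\one$. Given $x,\varphi$ for $V$ and $y,\psi$ for $V'$, we define a vector and a covector of $V\ot V'$ by
$$
x*y:=\Phi_V(y)\circ x,\qquad \varphi*\psi:=\varphi\circ\Phi_V(\psi).
$$
By Lemma \ref{Phi} both products are associative, unital, and natural in $V$ and $V'$.

Consider the two-sided bar construction $X:=A\ot\sB C\ot A$, with differential
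\begin{equation}\label{dX}
d(a\ot w\ot a')=a\ot dw\ot a'-\sum a\tau(w_{(1)})\ot w_{(2)}\ot a'+\sum(-1)^{|w_{(1)}|}a\ot w_{(1)}\ot\tau(w_{(2)})a',
\end{equation}
and set
$$
\sH(C):=H^0(X).
$$
The complex $X$ is a coalgebra in dg $A$-bimodules. Its counit $\varepsilon:X\to A$ sends $a\ot1\ot a'$ to $aa'$ and vanishes on non-empty words. Its coproduct is
$$
\Delta(a\ot w\ot a')=\sum(a\ot w_{(1)}\ot1)\ot_A(1\ot w_{(2)}\ot a').
$$
In the same way the coaction on $V$ gives a chain map $\nabla:E_V\to E_V\ot_AX$. We define the {\em matrix coefficient}
$$
\mc{\varphi}{x}:=(\varphi\ot1)\nabla(x)\in\sH(C).
$$

Now $X=E_I$ for the comodule $I:=A\ot_\tau\sB C$, and $h=\mc{\varepsilon}{h}$ for all $h\in\sH(C)$. A chain map representing a covector $\varphi$ determines a comodule map
$$
\hat\varphi:V\to I,\qquad v\mapsto\textstyle\sum\varphi(v_{(0)})\ot v_{(1)},
$$
with $\varphi=\varepsilon\circ\hat\varphi$ and $\mc{\varphi}{x}=\hat\varphi\circ x$. For every comodule map $u$ we have $\mc{\varphi\circ u}{x}=\mc{\varphi}{u\circ x}$.

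Using the comodule $I\ot I$, define a product on $\sH(C)$ by $hh':=\mc{\varepsilon*\varepsilon}{h*h'}$. Naturality with respect to $\hat\varphi\ot\hat\psi$ gives
\begin{equation}\label{product}
\mc{\varphi}{x}\,\mc{\psi}{y}=\mc{\varphi*\psi}{x*y}
\end{equation}
for all comodules. Hence the product is associative, and the trivial comodule provides a unit $\mc11$.

The trivial comodule also gives elements $s(a):=\mc a1$ and $t(a):=\mc1a$. They are the classes of $a\ot1\ot1$ and $1\ot1\ot a$. By (\ref{product}),
\begin{equation}\label{st}
\begin{aligned}
s(a)\mc\varphi x&=\mc{a\circ\varphi}{x},&\qquad \mc\varphi x\,s(a)&=\mc{\varphi\circ\Phi_V(a)}{x},\\
t(a)\mc\varphi x&=\mc{\varphi}{x\circ a},&\qquad \mc\varphi x\,t(a)&=\mc{\varphi}{\Phi_V(a)\circ x}.
\end{aligned}
\end{equation}
So $s$ is a homomorphism, $t$ is an anti-homomorphism, and their images commute. The bimodule structure $s(a)t(a')h$ is the one inherited from $X$.

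Call $V$ {\em good} if $E_V$ is homotopy equivalent, as a complex of right $A$-modules, to a projective module in degree zero.

\begin{theorem}\label{bialgebroid}
If $I$ is good, then $\sH(C)$ is a bialgebroid over $A$. A morphism $C\to C'$ of such pairs over $A$ induces a morphism of bialgebroids.
\end{theorem}

\begin{proof}
Write $H=\sH(C)$. For good $V$ and any complex $Y$ of left $A$-modules we have $H^0(E_V\ot_AY)=H^0(E_V)\ot_AH^0(Y)$. Therefore $\Delta$ and $\varepsilon$ make $H$ into a coalgebra in $A$-bimodules.

A comodule $V$ is good exactly when $\Phi_V\one$ is a retract in $\Tw$ of a direct sum of copies of $\one$. The components of such a retraction are vectors $e_j$ and covectors $e^j$ forming dual bases of $H^0(E_V)$. We have $\nabla x=\sum_je_j\ot\mc{e^j}{x}$, a finite sum. Hence
\begin{equation}\label{coproduct}
\Delta\mc\varphi x=\sum_j\mc{\varphi}{e_j}\ot\mc{e^j}{x},\qquad \varepsilon\mc\varphi x=\varphi\circ x.
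\end{equation}
Every element of $H$ is a matrix coefficient of the good comodule $I$, so it suffices to check the axioms on $h=\mc\varphi x$ and $h'=\mc\psi y$ with good $V$ and $V'$.

Put $\theta=\Phi_V(a)$, an $A$-linear endomorphism of $H^0(E_V)$. By (\ref{st}) the two sides of (\ref{ax1}) are
$$
\sum_j\mc{\varphi}{\theta e_j}\ot\mc{e^j}{x}\qquad\text{and}\qquad\sum_j\mc{\varphi}{e_j}\ot\mc{e^j\theta}{x}.
$$
Both are the image of $(\theta\ot1)\nabla x$ under $\mc{\varphi}{-}\ot1$.

Apply $\Phi_V$ to a retraction for $V'$ with components $g_l,g^l$. Since $\Phi_V$ preserves direct sums, $\Phi_{V\ot V'}\one$ is a retract of a sum of copies of $\Phi_V\one$. It follows that $V\ot V'$ is good, with dual bases $e_j*g_l$ and $e^j*g^l$. Now (\ref{ax2}) follows from (\ref{product}) and (\ref{coproduct}).

All three terms of (\ref{ax3}) equal $\varphi\circ\Phi_V(\psi\circ y)\circ x$. The axioms for the unit are clear. Finally, a morphism $C\to C'$ turns $\sB C$-comodules into $\sB C'$-comodules without changing the functors $\Phi_V$. So it preserves matrix coefficients and their products, and it commutes with $\Delta$ and $\varepsilon$ on the chain level.
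\end{proof}

\subsection{Admissible pairs}
A pair is {\em admissible} if $A_0=R$ and $H^\bullet(C_0)\cong\wedge_RL_0$ as an algebra, where $L_0$ is a finitely generated projective module in degree one and $p$ induces the projection onto $R$.

\begin{proposition}\label{flat}
For an admissible pair, $I$ is good. The bialgebroid $\sH(C)$ is free over $K$ and commutes with change of $K$. Equivalences of admissible pairs over $A$ induce isomorphisms. The filtration of $\sH(C_0)$ by word length has associated graded module $\odot_RL_0$, where $x_1\cdots x_n$ corresponds to the shuffle product of $[x_1],\ldots,[x_n]$.
\end{proposition}

\begin{proof}
The length filtration of $X_0$ is increasing, exhaustive and bounded below, so its spectral sequence converges. The first page is the bar complex of the algebra $\wedge_RL_0$ over $\kk$ with coefficients in $R$ on both sides. The second page is therefore
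$$
\mathrm{Tor}^{\wedge_RL_0}_n(R,R)=\odot^n_RL_0,
$$
by the Koszul resolution, with the identification given by shuffle products. The group $\mathrm{Tor}_n$ has internal degree $n$, hence total degree zero. So the cohomology of $X_0$ lies in degree zero and has the stated associated graded module. In particular, $P_0:=H^0(X_0)$ is a projective right $R$-module. The complex $X_0$ is semifree as a right $R$-module, so it is homotopy equivalent to $P_0$.

As $\fm$ is nilpotent, $P_0$ lifts to a projective right $A$-module $P$. The complex $\fm X$ has a finite filtration with quotients $X_0$. Hence $H^1(\fm X)=0$ and $H^0(X)\to P_0$ is onto. We can thus choose a chain map $P\to X$ which is a homotopy equivalence modulo $\fm$. Its cone is a complex of projective modules, so a contraction modulo $\fm$ lifts to an $A$-linear map $\sigma$. The null-homotopic map $d\sigma+\sigma d$ is congruent to the identity and hence invertible. So the cone is contractible.

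Thus $I$ is good, $\sH(C)\cong P$, and $\sH(C)_0=\sH(C_0)$. The remaining assertions concern maps of free modules which are isomorphisms modulo a nilpotent ideal.
\end{proof}

\section{\bf Quantization of Lie bialgebroids}

\subsection{The quantization functor}
Let $L$ be a $K$-Lie bialgebroid inducing $\pi$. Lemma \ref{anchor} and (\ref{functorC}) give a pair $\sC(\wedge L,-\delta)\to\CH(A_\pi)$. It is admissible by (\ref{unit}), since $\delta\equiv0$ modulo $\fm$. We define
$$
\sQ(L):=\sH\big(\sC(\wedge L,-\delta)\big).
$$
This is a bialgebroid over $A_\pi$, free over $K$. It is functorial in $L$ and commutes with change of $K$. It remains to compute it to first order.

\subsection{Enveloping algebras}
For a cocycle $\xi\in C^1$ let $h_\xi\in\sH(C)$ be the class of $1\ot[\xi]\ot1$. It is primitive, and $f(\xi)$ is a derivation of $A$.

\begin{lemma}\label{relations}
Let $\xi,\xi_1,\ldots,\xi_n\in C^1$ be cocycles, $c\in C^0$ and $a\in A$. Then
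\begin{itemize}
\item[(i)] $h_{dc}=t(pc)-s(pc)$;
\item[(ii)] $h_{c\cup\xi}=s(pc)h_\xi$ if $dc=0$;
\item[(iii)] $h_\xi s(a)-s(a)h_\xi=s(f(\xi)a)$;
\item[(iv)] $h_{\xi_1}\cdots h_{\xi_n}$ is the class of $1\ot[\xi_1]\cdots[\xi_n]\ot1$. In particular, $[h_{\xi_1},h_{\xi_2}]=h_{[\xi_1,\xi_2]}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii) apply (\ref{dX}) to $1\ot[c]\ot1$ and to $1\ot[c|\xi]\ot1$.

Let $V_\xi$ be the comodule with basis $v,e$ in degree zero and coaction $v\mapsto v\ot1$, $e\mapsto e\ot1+v\ot[\xi]$. The complex $E_{V_\xi}$ has zero differential, and $h_\xi=\mc\varphi e$ for the covector with $\varphi(v)=1$ and $\varphi(e)=0$. By (\ref{Phig}), $\Phi_{V_\xi}(a)$ sends $v$ to $v\ot a$ and $e$ to $e\ot a+v\ot f(\xi)a$. So (iii) follows from (\ref{st}).

Derivations kill the unit of $A$. Therefore, in $V_{\xi_1}\ot\ldots\ot V_{\xi_n}$, we have $\varphi*\ldots*\varphi=\varphi\ot\ldots\ot\varphi$ and $e*\ldots*e=e\ot\ldots\ot e$. Now (iv) follows from (\ref{product}).
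\end{proof}

\begin{proposition}\label{enveloping}
The assignment $\xi\mapsto h_\xi$ gives natural isomorphisms of bialgebroids
\begin{itemize}
\item[(i)] $U(H^1(C))\cong\sH(C)$ for every admissible pair over $\kk$;
\item[(ii)] $U(L)\cong\sQ(L)$ for every $K$-Lie bialgebroid with $\delta=0$.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases $A=R\ot_\kk K$, the Gerstenhaber algebra $H^\bullet(C)$ is $\wedge L$ for a Lie algebroid $L$, and $p$ identifies $H^0(C)$ with $A$. Lemma \ref{relations}(i), applied to cocycles $c$, gives $s=t$. Applied to arbitrary $c$, it then shows that $h_\xi$ depends only on the class $x\in L$ of $\xi$. As $f$ preserves brackets, $f(\xi)=\rho(x)$.

Parts (ii)--(iv) of the lemma now give the defining relations of $U(L)$, so we obtain a morphism of bialgebroids $U(L)\to\sH(C)$. By (iv), it sends $x_1\cdots x_n$ to the shuffle product of the $[\xi_j]$ plus shorter words. By Proposition \ref{flat} and the Poincar\'e--Birkhoff--Witt theorem it is an isomorphism modulo $\fm$, hence an isomorphism.
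\end{proof}

In particular, $\sQ(L)$ is always a $K$-quantum groupoid, with reduction $U(L_0)$.

\subsection{The classical limit}

\begin{proposition}\label{first}
Let $L$ be a $\kk[\epsilon]$-Lie bialgebroid with differential $\epsilon\delta$. Then formulae (\ref{limit}) for $\sQ(L)$ give $\delta$.
\end{proposition}

\begin{proof}
Identify $L$ with $L_0[\epsilon]$ as a module. The chain map (\ref{unit}) satisfies $d\circ i=-\epsilon\, i\circ\delta$.

For $r\in R$, the element $\tilde r:=p(i(r))$ is a lift of $r$. Lemma \ref{relations}(i) gives
$$
s(\tilde r)-t(\tilde r)=-h_{d\,i(r)}=h_{\epsilon\, i(\delta r)}=\epsilon\,\delta r.
$$

Let $x\in L_0$ and $\delta x=\sum_jy_j\wedge z_j$. Modulo $\epsilon$ the map $i$ is multiplicative on cohomology, so
$$
i(\delta x)\equiv\sum_j i(y_j)\cup i(z_j)+d\zeta\pmod\epsilon
$$
for some $\zeta$ of degree one. Then $\xi:=i(x)+\epsilon\zeta$ satisfies $d\xi=-\epsilon\sum_ji(y_j)\cup i(z_j)$. As $\tau$ vanishes on letters of degree one, the element
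$$
\tilde x:=1\ot\Big([\xi]+\epsilon\sum_j[\,i(y_j)\,|\,i(z_j)\,]\Big)\ot1
$$
is a cycle in $X$. Its class lifts $x$. Deconcatenation gives
$$
\Delta\tilde x=\tilde x\ot1+1\ot\tilde x+\epsilon\sum_jy_j\ot z_j .
$$
Hence $\Delta^1x-(\Delta^1x)^{op}=\delta x$.
\end{proof}

\subsection{Proof of Theorem A}
For a formal Lie bialgebroid $L$ set $\sQ(L):=\varprojlim\sQ(L/\hbar^n)$. By Propositions \ref{flat} and \ref{enveloping} this is a quantum groupoid over $A_\pi$, and it is functorial in $L$.

Its action on the base is $\mc\varphi x\triangleright a=\varphi\circ\Phi_V(a)\circ x$. Modulo each power of $\hbar$ this is a finite sum of terms $a'aa''$ and $a'f(c)(a)a''$, with $c\in C^1$ and products taken in $A_\pi$. So $\sQ(L)$ is local.

For an ordinary Lie bialgebroid $(L,\delta)$, the quantum groupoid $\sQ(L[[\hbar]],\hbar\delta)$ has classical limit $(L,\delta)$ by Proposition \ref{first}. \hfill$\square$

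\subsection{Examples}
Theorem A requires no regularity, triangularity or integrability. It applies to the Lie bialgebroid of any Poisson groupoid \cite{MX}, including the dynamical Poisson groupoids of \cite{EV}. It also applies to any pair of transverse Dirac structures in a Courant algebroid \cite{LWX}. Taking $\kk=\mathbb C$ and the two eigenbundles of a generalized complex structure, we obtain a quantum groupoid for every generalized complex manifold.

\section{\bf Dequantization}

\subsection{The open-closed pair of a quantum groupoid}
Let $(H,A)$ be a local $K$-quantum groupoid. Since $H$ is free over $K$ and $U(L_0)$ is projective over $R$, the bimodule $H$ is projective over $A$ on either side. Put
$$
\cO(n):=H^{\ot_An},\qquad \cO(0):=A.
$$
The category of $H$-modules is monoidal under $\ot_A$, and $\cO(n)$ is the module of natural maps $M_1\ot\ldots\ot M_n\to M_1\ot_A\ldots\ot_AM_n$. So $\cO$ is a non-symmetric operad with the associative multiplication $1\ot1\in\cO(2)$. Let $C_H$ be its brace algebra.

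The algebra $A$ is the initial $\cO$-algebra. By locality this gives a brace morphism $C_H\to\CH(A)$. Modulo $\fm$, the complex $C_H$ is the cobar complex of the $R$-coalgebra $U(L_0)$, whose cohomology is $\wedge_RL_0$ (see \cite{Ca}). So the pair is admissible.

\begin{proposition}\label{reconstruction}
There is an isomorphism of bialgebroids $\kappa:\sH(C_H)\to H$ over $A$, compatible with change of $K$.
\end{proposition}

\begin{proof}
Let $A'=\bigoplus_n\cO(n)\ot(Ky_1\oplus Ky_2)^{\ot n}$ be the free $\cO$-algebra on two generators. Then $(C_H,A')$ is also an open-closed pair. Its functors $\Phi'_V$ are compatible with the $\Phi_V$ under extension of scalars, because $A\to A'$ is a morphism of $\cO$-algebras. For $z=\mc\varphi x\in\sH(C_H)$ and $b\in A'$ put
$$
z\triangleright b:=\varphi\circ\Phi'_V(b)\circ x\in A'.
$$
By naturality with respect to $\hat\varphi$, this depends only on $z$. Formulae (\ref{product})--(\ref{coproduct}) give
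\begin{gather*}
(zz')\triangleright b=z\triangleright(z'\triangleright b),\qquad
z\triangleright(bb')=\textstyle\sum(z_{(1)}\triangleright b)(z_{(2)}\triangleright b'),\\
(s(a)t(a'))\triangleright b=aba',\qquad z\triangleright1=\varepsilon(z).
\end{gather*}

The operation $z\triangleright$ commutes with all endomorphisms of the $\cO$-algebra $A'$. Rescaling the generators shows that $z\triangleright y_1=\kappa(z)\ot y_1$ for a unique $\kappa(z)\in\cO(1)=H$. Substituting $b$ for $y_1$ shows that $z$ acts on all of $A'$ as $\kappa(z)$. Evaluating the displayed identities on $y_1$, on $y_1y_2$ and on $1$, we see that $\kappa$ is a morphism of bialgebroids.

Modulo $\fm$ we have $\kappa(h_\xi)=\xi$ for $\xi\in L_0$. By Proposition \ref{enveloping}(i), $\kappa$ is an isomorphism modulo $\fm$, hence an isomorphism.
\end{proof}

\subsection{From dg Gerstenhaber algebras to Lie bialgebroids}
In this subsection we work over $\kk[[\hbar]]$, and $\cT_\pi=(\cT_{poly}[[\hbar]],[\pi,\ ])$ with $\pi\equiv0$ modulo $\hbar$. We use the model structures of \cite{Hi} on algebras over dg operads. Their weak equivalences are the quasi-isomorphisms and their fibrations are the surjections. Cofibrant algebras over our operads are torsion-free.

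\begin{proposition}\label{strict}
Let $\cG\to\cT_\pi$ be a morphism of torsion-free dg Gerstenhaber algebras. Assume that $H^\bullet(\cG_0)\cong\wedge_RL_0$ as an algebra, with $L_0$ finitely generated projective, and that the morphism induces the identity of $R$ on $H^0(\cG_0)$. Then $\cG$ is connected over $\cT_\pi$, by equivalences of torsion-free dg Gerstenhaber algebras, to $(\wedge L,-\delta)$ for a formal Lie bialgebroid $L$ inducing $\pi$.
\end{proposition}

\begin{proof}
{\em Step 1: a resolution.}
We may assume that $\cG\to\cT_\pi$ is onto. The kernel $J_\cG$ of $\cG\to\cT_\pi\to R[[\hbar]]$ is a dg ideal for the product and is closed under the bracket.

We construct a quasi-free Gerstenhaber algebra $\cF\to\cG$ on two sets of generators, $N$ and $N'$. Let $Y$ be the span of the Lie words in $N$, and let $J$ be the ideal for the product generated by $Y$. The Leibniz rule gives $[J,J]\subset J$. Start with no generators and repeat the following step countably many times. For each cycle $z\in J$ and each $g\in J_\cG$ such that $dg$ is the image of $z$, add to $N$ a generator which has differential $z$ and maps to $g$. Do the same with $(\cF,\cG,N')$ in place of $(J,J_\cG,N)$.

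In the union, $J$ is a dg ideal, and both $\cF\to\cG$ and $J\to J_\cG$ are quasi-isomorphisms. Hence so is $S:=\cF/J\to R[[\hbar]]$. We have
\begin{equation}\label{filtration}
[J^m,J^n]\subset J^{m+n-1},\qquad\text{where } J^n:=\cF\text{ for }n\leq0.
\end{equation}

Denote the adjunction of a unit by a superscript $+$. As a commutative algebra, $\cF$ is free on the span of all Lie words, in which $Y$ is a direct summand. Order these words by the multisets of stages at which their letters were added. The differential of a word involves only smaller words. Hence $\cF^+$ and $S^+$ are cofibrant commutative dg algebras, and $J/J^2=S^+\ot Y$ is a semifree $S^+$-module. Moreover,
$$
J^n/J^{n+1}=\odot^n_{S^+}(J/J^2)\qquad\text{for } n\geq1.
$$

{\em Step 2: the filtration modulo $\hbar$.}
The subalgebra $\tau_{\leq0}\cF_0^+$, consisting of the elements of negative degree and the cycles of degree zero, has cohomology $R^+$. Let $D$ be a cofibrant resolution of it. Then $D\to S_0^+$ is a quasi-isomorphism.

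We have $H^1(J_0)=H^1(\cF_0)=L_0$, and this module is projective over $R^+$. So there are a cofibrant $D$-module $M$, with cohomology $L_0$ in degree one, and a map $M\to J_0$ inducing the identity on $H^1$. We obtain a commutative square
$$
\begin{array}{ccc}
\odot_DM&\longrightarrow&\cF_0^+\\
\downarrow&&\downarrow\\
D&\longrightarrow&S_0^+
\end{array}
$$
of cofibrant commutative dg algebras. The upper arrow is a quasi-isomorphism, since both sides have cohomology $(\wedge_RL_0)^+$.

Quasi-isomorphisms of cofibrant algebras induce quasi-isomorphisms of their modules of K\"ahler differentials, which are cofibrant modules \cite{Hi}. Comparing the conormal sequences of the vertical arrows, we find that $M\to J_0/J_0^2$ is a quasi-isomorphism. Hence so is $\odot^n_DM\to J_0^n/J_0^{n+1}$ for every $n\geq1$. This has two consequences:
\begin{itemize}
\item[(1)] for all $n\geq0$, the cohomology of $J_0^n/J_0^{n+1}$ is $\wedge^n_RL_0$, placed in degree $n$;
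\item[(2)] the map from $\cF_0$ to its $J_0$-adic completion is a quasi-isomorphism.
\end{itemize}
For (2), note that the same statement holds for $\odot_DM$, because $\odot_D^nM$ is acyclic for large $n$.

{\em Step 3: d\'ecalage.}
Let $\widehat\cF:=\varprojlim\cF/(J^n+\hbar^n\cF)$, and let $F^n$ be the closure of $J^n$. By (\ref{filtration}) this is a dg Gerstenhaber algebra. As a module it is the product of the $\hbar$-adic completions of the $J^n/J^{n+1}$, so it is torsion-free. It maps to $\cT_\pi$, with $F^n$ going to polyvectors of degree at least $n$. By (2), $\cF\to\widehat\cF$ is an equivalence.

By (1), the cohomology $\mathcal E^n$ of $F^n/F^{n+1}$ lies in degree $n$ and is topologically free with reduction $\wedge^n_RL_0$. We have $\mathcal E^0=R[[\hbar]]$. Hence $L:=\mathcal E^1$ is finitely generated projective over $R[[\hbar]]$, and $\mathcal E:=\bigoplus\mathcal E^n=\wedge L$. By (\ref{filtration}), $\mathcal E$ is a dg Gerstenhaber algebra whose differential $-\delta$ is the connecting map. This map vanishes modulo $\hbar$, because it vanishes for $\odot_DM$. So $L$ is a formal Lie bialgebroid.

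Consider the dg Gerstenhaber subalgebra $\mathcal Z\subset\widehat\cF$ given by
$$
\mathcal Z^n:=\{z\in F^n\ :\ |z|=n,\ dz\in F^{n+1}\}.
$$
Since $\widehat\cF/F^n$ has no cohomology in degrees $\geq n$, the inclusion $\mathcal Z\subset\widehat\cF$ is a quasi-isomorphism. The natural surjection $\mathcal Z\to\mathcal E$ has, in degree $n$, the kernel
$$
(F^{n+1})^n+d\,(F^n)^{n-1},
$$
where the outer superscript is the degree. This kernel is acyclic, because completeness gives $H^n(F^{n+1})=0$. It also maps to zero in $\cT_\pi$, for degree reasons. We have therefore constructed equivalences
$$
\cG\longleftarrow\cF\longrightarrow\widehat\cF\longleftarrow\mathcal Z\longrightarrow(\wedge L,-\delta)
$$
over $\cT_\pi$. The resulting map $\wedge L\to\cT_\pi$ preserves products and brackets and is the identity in degree zero, so it equals $\wedge\rho$. As it commutes with the differentials, $L$ induces $\pi$.
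\end{proof}

\subsection{Proof of Theorem B}
The $L_\infty$-part of $\mathcal U$ is a quasi-isomorphism, so it induces a bijection on gauge classes of formal Maurer--Cartan elements. This proves the last assertion of the theorem.

\smallskip

{\em Essential surjectivity.}
Let $H$ be a local quantum groupoid over $A_\pi$. Put $C_H:=\varprojlim C_{H/\hbar^n}$, a torsion-free brace algebra over $\CH(A_\pi)$.

The functor (\ref{functorC}) induces an equivalence between the homotopy categories of dg Gerstenhaber algebras over $\cT_\pi$ and of brace algebras over $\CH(A_\pi)$. Indeed, the quasi-isomorphisms $\Ger\leftarrow\Ger_\infty\to\Br$ give Quillen equivalences \cite{Hi}. The morphism $\mathcal U^\pi$ is represented by a strict quasi-isomorphism from the bar-cobar resolution of $\cT_\pi$ to $\iota^*\CH(A_\pi)$. All algebras are fibrant, so quasi-isomorphic algebras have equivalent homotopy categories of objects over them. The composite of these equivalences is (\ref{functorC}).

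Hence there is a cofibrant $\cG$ over $\cT_\pi$ such that $\sC(\cG)$ and $C_H$ receive quasi-isomorphisms, over $\CH(A_\pi)$, from one cofibrant brace algebra. All three algebras are torsion-free, so these maps are equivalences. In particular, $\cG$ satisfies the hypotheses of Proposition \ref{strict}.

That proposition gives a formal Lie bialgebroid $L$ inducing $\pi$, together with a chain of equivalences over $\CH(A_\pi)$ between $\sC(\wedge L,-\delta)$ and $C_H$. Reduce this chain modulo $\hbar^n$ and apply Propositions \ref{flat} and \ref{reconstruction}. We get compatible isomorphisms $\sQ(L/\hbar^n)\cong H/\hbar^n$, hence $\sQ(L)\cong H$.

\smallskip

{\em Full faithfulness.}
Let $\phi:\sQ(L)\to\sQ(L')$ be an isomorphism over $A_\pi$, and put $K_n:=\kk[\hbar]/\hbar^n$. We show by induction that over $K_n$ there is a unique isomorphism $g_n$ of Lie bialgebroids with $\sQ(g_n)=\phi$. For $n=1$ this follows from Proposition \ref{enveloping}, by restricting $\phi$ to primitive elements.

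Given $g_n$, lift it to an isomorphism of modules over $R\ot_\kk K_{n+1}$. We may then regard $L$ and $L'$ as two structures on one module which agree over $K_n$, with $\phi$ equal to the identity over $K_n$. Consider the ring
$$
K':=K_{n+1}\times_{K_n}K_{n+1}\ \cong\ K_{n+1}\times_\kk\kk[\epsilon],\qquad (a,\ a+b\hbar^n)\longmapsto(a,\ a(0)+b\epsilon),
$$
where $b\in\kk$. The pairs $(L,L)$ and $(L,L')$ are $K'$-Lie bialgebroids, both inducing $(\pi,\pi)$. Since $\sQ$ takes free values and commutes with change of rings, $(\id,\phi)$ is an isomorphism $\sQ(L,L)\to\sQ(L,L')$.

Now pass to the quotient $\kk[\epsilon]$. There $(L,L)$ becomes the constant family $L_0[\epsilon]$, and $(L,L')$ becomes a $\kk[\epsilon]$-Lie bialgebroid $L_\epsilon$. We get an isomorphism
$$
\phi_\epsilon:U(L_0)[\epsilon]\longrightarrow\sQ(L_\epsilon)
$$
which is the identity modulo $\epsilon$. The source has zero classical limit, so the differential of $L_\epsilon$ vanishes by Proposition \ref{first}. Thus $\sQ(L_\epsilon)=U(L_\epsilon)$ by Proposition \ref{enveloping}(ii). Restricting to primitive elements, we find that $\phi_\epsilon=\sQ(1+\epsilon\gamma)$ for a unique isomorphism $1+\epsilon\gamma:L_0[\epsilon]\to L_\epsilon$.

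The map $(1,1+\hbar^n\gamma)$ is then an isomorphism $(L,L)\to(L,L')$ whose image under $\sQ$ is $(\id,\phi)$. Indeed, both statements hold over each factor of $K_{n+1}\times_\kk\kk[\epsilon]$. So $g_{n+1}:=1+\hbar^n\gamma$ has the required property. Any other such isomorphism reduces to $g_n$ and gives the same $\phi_\epsilon$, hence the same $\gamma$. This completes the induction, and $\varprojlim g_n$ is the unique isomorphism $L\to L'$ which $\sQ$ sends to $\phi$. \hfill$\square$

\end{document}
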